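# The guiding-centre limit of the three-dimensional Vlasov–Poisson system in a general magnetic field: strong convergence and optimal rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Vlasov–Poisson system with Coulomb interaction in an external field $B(x)/\varepsilon$ of variable direction and strength, on an arbitrary time interval $[0,T]$. For integrable data of finite energy we prove convergence of the particle trajectories to a guiding-centre flow, even if $B$ has null points or lines. The distribution function converges strongly if the datum is gyrotropic, and strongly in the two-scale sense if $|B|$ is constant. For bounded, rapidly decaying data and nondegenerate $B$ we prove density bounds uniform in $\varepsilon$ and the rate $\varepsilon^{1-o(1)}$. Hölder data give the optimal rate $\varepsilon$. For smooth prepared data we justify the expansion to every order.

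## 1. Introduction and results

Write $z=(x,v)\in\mathbb R^6$ and $K(x)=x/(4\pi|x|^3)$. We consider
$$
\partial_tf+v\cdot\nabla_xf+\Big(E+\frac{v\times B(x)}{\varepsilon}\Big)\cdot\nabla_vf=0,\qquad E=K*\rho,\quad \rho=\int f\,dv,\quad f(0)=f_0. \tag{VP}
$$

### Previous results

- Frénod and Sonnendrücker [1] treat constant $B$ and $f_0\in L^1\cap L^2$ with finite kinetic energy. Along a subsequence, $f^\varepsilon$ converges weakly and weakly two-scale, and $E^\varepsilon$ converges in $L^\infty_tL^2_{\rm loc}$.
- Golse and Saint-Raymond [2] obtain weak limits also for certain nonconstant fields.
- For a *prescribed* regular electric field, general geometry is treated by Bostan [3] and by Filbet and Rodrigues [4]. The latter prove errors $O(\varepsilon)$ and $O(\varepsilon^2)$ in the Wasserstein distance $W_1$. They extend these to a nonlinear system with a *smoothed* interaction, using well-prepared data at second order.
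- Bostan [5] derives second-order approximations of (VP) in curved fields in a smooth setting, for well-prepared and for general data.
- For fixed $\varepsilon$ and bounded nonuniform $B$, Wu [6] recently proved moment propagation and global classical existence. The constants there depend on the size of $B/\varepsilon$.

To my knowledge, the following are new for the Coulomb problem: convergence of trajectories and strong convergence in the energy class, even for constant $B$ (Theorem A); uniform density bounds and rates for nonsmooth data in general geometry on arbitrary time intervals (Theorem B); and validity to all orders on such intervals (Theorem C).

### Hypotheses and notation

- **(B)** $B\in C^2(\mathbb R^3;\mathbb R^3)$, $\operatorname{div}B=0$, and $\mathcal N=\{B=0\}$ has zero two-dimensional Hausdorff measure.
- **(B+)** In addition, $B,\nabla B,\nabla^2B$ are bounded and $\inf|B|>0$.
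- **(F)** $f_0\ge0$, $\int(1+|v|^2)f_0<\infty$, and $K*\rho_0\in L^2$.
- **(F+)** $f_0\ge0$, and $e^{\lambda|v|}f_0\in L^1\cap L^\infty$ for every $\lambda$.

The data of [1] satisfy (F), since for them $\rho_0\in L^1\cap L^{7/5}\subset L^{6/5}$. Condition (F+) implies (F) and allows Maxwellian tails.

Put $\nu=f_0\,dz$ and $D=\{f_0>0\}$. A *solution* of (VP) means a Lagrangian solution of finite energy: a measurable family of absolutely continuous curves $\Phi_t(z)=(X_t,V_t)$, $z\in D$, with $\Phi_0(z)=z$, such that:

1. $(\Phi_t)_\#(1_D\,dz)\le dz$ for all $t$;
2. with $f(t)\,dz=(\Phi_t)_\#\nu$ and $E=K*\rho$, almost every curve solves $\dot X=V$, $\dot V=E(t,X)+V\times B(X)/\varepsilon$;
3. $\int|v|^2f(t)+\int|E(t)|^2$ does not exceed its initial value.

Classical solutions with compactly supported data are of this kind. If $f_0\in L^2$, then $f$ is a distributional solution with the bounds used in [1]. By condition 1, push-forward by $\Phi_t$ contracts all $L^p$ norms of densities carried by $D$. For such a density $h$ and any $\psi\ge0$,
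$$
0\le h\le\psi\circ\Phi_t\quad\Longrightarrow\quad(\Phi_t)_\#(h\,dz)\le\psi\,dz. \tag{1}
$$

On $\Omega=\mathbb R^3\setminus\mathcal N$ set
$$
\beta=|B|,\quad b=B/\beta,\quad u=v\cdot b,\quad v_\perp=v-ub,\quad \mu=\frac{|v_\perp|^2}{2\beta},\quad \Pi(x,v)=(x,u,\mu).
$$
The gyration and the gyroaverage are
$$
\mathsf R_\theta(x)v=ub+\cos\theta\,v_\perp+\sin\theta\,v\times b,\qquad \langle p\rangle=\frac1{2\pi}\int_0^{2\pi}p(x,\mathsf R_\theta v)\,d\theta .
$$
We call $p$ *gyrotropic* if $p=\langle p\rangle$. Let $m=2\pi\beta\,dx\,du\,d\mu$ on $\Omega\times\mathbb R^2$, so that $\Pi_\#dz=1_{\mu>0}\,m$. Define $g_0$ by $\Pi_\#\nu=g_0m$. Then $g_0\circ\Pi=\langle f_0\rangle$.

For a field $H(t,x)$ put
$$
A_H(t,x,u,\mu)=\big(ub,\ b\cdot(H-\mu\nabla\beta),\ 0\big).
$$
The guiding-centre system is
$$
\partial_tg+A_E\cdot\nabla g=0,\qquad E=K*\rho,\quad\rho=2\pi\beta\int g\,du\,d\mu,\quad g(0)=g_0. \tag{GC}
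$$
A solution is a family of integral curves $Z_t$ of $A_E$ with $Z_0=\mathrm{id}$, $(Z_t)_\#(1_{g_0>0}\,m)\le m$ and $g(t)m=(Z_t)_\#(g_0m)$. A solution of either system is *bounded* if $\sup_{t\le T}\|\rho(t)\|_\infty<\infty$.

When $\beta$ is constant we also use
$$
\tilde\Pi^\varepsilon_t(x,v)=(x,\mathsf R_{-\beta t/\varepsilon}(x)v),\qquad \tilde A_H=\frac1{2\pi}\int_0^{2\pi}q_H\,d\tau,
$$
$$
q_H(t,\tau,x,w)=\Big(\mathsf R_\tau w,\ \mathsf R_{-\tau}H+\big[(\mathsf R_\tau w)\cdot\nabla_x\mathsf R_{-\tau}\big]\mathsf R_\tau w\Big).
$$
For constant $B$ this gives $\tilde A_H=((w\cdot b)b,(H\cdot b)b)$.

### Results

**Theorem A (energy class).** Assume (B) and (F), and let $T>0$. For every $\varepsilon>0$, (VP) has a solution on $[0,T]$. Let $(\Phi^n,f^n,E^n)$ be any solutions with $\varepsilon_n\to0$. Along a subsequence there is a solution $(Z,g,E)$ of (GC) with the following properties.

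**(a)** We have
$$\sup_{t\le T}|\Pi\circ\Phi^n_t-Z_t\circ\Pi|\to0\quad\text{in $\nu$-measure.}$$
Moreover $f^n\rightharpoonup g\circ\Pi$ weakly in $L^1((0,T)\times\mathbb R^6)$, and $E^n\to E$ in $C([0,T];L^q_{\rm loc})$ for $q<2$. One may take $q=2$ if $f_0\in L^2$.

**(b)** If $f_0$ is gyrotropic, then for each $p\in[1,\infty)$ with $f_0\in L^p$,
$$\sup_{t\le T}\|f^n(t)-g(t)\circ\Pi\|_{L^p}\to0 .$$

**(c)** If $\beta$ is constant, then for the same $p$, and without gyrotropy,
$$\sup_{t\le T}\|f^n(t)-\tilde g(t)\circ\tilde\Pi^{\varepsilon_n}_t\|_{L^p}\to0 ,$$
where $\tilde g(t)$ is the push-forward of $f_0$ along integral curves of $\tilde A_E$.

For a constant unit field, the two-scale profile of [1] is $(2\pi)^{-1}\tilde g(t,x,\mathsf R_{-\tau}v)$. Thus (c) makes the convergence in [1] strong and uniform in time, under weaker assumptions on $f_0$. Gyrotropy is necessary in (b), as one sees at $t=0$.

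**Theorem B (uniform bounds and rates).** Assume (B+) and (F+), and let $T>0$. Then (GC) has a unique bounded solution on $[0,T]$. There is $\varepsilon_0\in(0,1/2]$ such that, for $\varepsilon\le\varepsilon_0$, (VP) has a bounded solution on $[0,T]$. Every such solution satisfies $\|\rho^\varepsilon(t)\|_\infty\le C_*(1+t)^3$, with $C_*$ independent of $\varepsilon$ and $T$, and
$$
\Big\|\sup_{t\le T}|\Pi\circ\Phi^\varepsilon_t-Z_t\circ\Pi|\Big\|_{L^2(\nu)}+\sup_{t\le T}\|E^\varepsilon-E\|_{L^2(\mathbb R^3)}\le C\varepsilon\,e^{C\sqrt{\log(1/\varepsilon)}}. \tag{2}
$$
If $f_0$ is uniformly Hölder continuous, the right side can be replaced by $C\varepsilon$. This order is optimal.

No preparation of the data is assumed here. The left side of (2) bounds $W_2(\rho^\varepsilon,\rho)$ and $W_2(\Pi_\#f^\varepsilon,gm)$.

**Theorem C (all orders).** Let $B\in C^\infty$ satisfy (B+), and let $0\le f_0\in C_c^\infty$ be gyrotropic. There are smooth functions $F_0=g\circ\Pi,F_1,F_2,\dots$, independent of $\varepsilon$, with the following property. Given $T,M>0$ and $N\ge1$, there are $\varepsilon_0,C$ such that, for $\varepsilon\le\varepsilon_0$, every $C^1$ datum with $|f^\varepsilon(0)|\le M1_{|z|\le M}$ generates a classical solution on $[0,T]$, and
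$$
\sup_{t\le T}\Big\|f^\varepsilon(t)-\sum_{k<N}\varepsilon^kF_k(t)\Big\|_{L^2}\le C\Big\|f^\varepsilon(0)-\sum_{k<N}\varepsilon^kF_k(0)\Big\|_{L^2}+C\varepsilon^N .
$$
No sign condition on $f^\varepsilon(0)$ is needed. In particular, $f^\varepsilon(0)=f_0$ gives $\|f^\varepsilon-g\circ\Pi\|_{L^2}\le C\varepsilon$.

**Scope.** Theorem A concerns Lagrangian solutions and does not assert uniqueness in the energy class. All results concern the time scale of [1], not times of order $1/\varepsilon$.

**Methods.** Averaging along a trajectory and the formal Hilbert expansion are classical; see [3, 4, 5]. Lemma 3 adapts the logarithmic functional of Crippa–De Lellis [7] and Bouchut–Crippa [8] to curves that solve the limit equation only up to a rapidly oscillating remainder. For $B=0$, Lagrangian solutions are constructed in [9, 10]. The avoidance of $\mathcal N$ is in the spirit of Aizenman [11]. The rate uses Loeper's inequality [12] and an anisotropic weight as in [13, 14]. The uniform density bound comes from a bootstrap on the magnetic moment $\mu$: its near-conservation lets velocities spread in only one direction, which makes the estimate for $E$ sublinear.

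## 2. Averaging along one trajectory

Let $F\in L^1(0,T;\mathbb R^3)$, and let $(X,V)$ solve
$$\dot X=V,\qquad\dot V=F(t)+V\times B(X)/\varepsilon,\qquad X\in\Omega. \tag{3}$$
Set $\mathcal L=(v\times B)\cdot\nabla_v$ and
$$Sp=\frac1{2\pi\beta}\int_0^{2\pi}(\theta-\pi)\,p(t,x,\mathsf R_\theta v)\,d\theta .$$
Since $\mathcal L[p(t,x,\mathsf R_\theta v)]=\beta\,\partial_\theta[p(t,x,\mathsf R_\theta v)]$, integration by parts gives $\mathcal LSp=p-\langle p\rangle$. Hence, along (3), for $p\in C^1$,
$$
p-\langle p\rangle=\varepsilon\frac d{dt}(Sp)-\varepsilon(\partial_t+v\cdot\nabla_x+F\cdot\nabla_v)Sp. \tag{4}
$$

**Lemma 1.** Let $\Sigma_0\subset\Omega$ be compact, or let $\Sigma_0=\mathbb R^3$ under (B+). Suppose that $X\in\Sigma_0$ and $|V|\le R$ on $[0,t]$, with $R\ge1$. Let $H\in C^1_b([0,t]\times\mathbb R^3)$ and $\Lambda=1+\|H\|_{C^1_{t,x}}$. Then $Y=\Pi(X,V)$ satisfies
$$
\Big|Y_t-Y_0-\int_0^tA_H(s,Y_s)\,ds\Big|\le CR^4\Big[\varepsilon\Lambda\Big(1+t+\int_0^t|F|\Big)+\int_0^t|F(s)-H(s,X_s)|\,ds\Big],
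$$
where $C=C(B,\Sigma_0)$. If $\beta$ is constant, the same holds for $Y_t=\tilde\Pi^\varepsilon_t(X_t,V_t)$ with $\tilde A_H$.

*Proof.* Since $\mathcal L\Pi=0$, we have $\dot Y=p_H+(F-H)\cdot\nabla_v\Pi$, where
$$
p_H=(v\cdot\nabla_x+H\cdot\nabla_v)\Pi=\Big(v,\ H\cdot b+\zeta,\ \frac{H\cdot v_\perp-u\zeta-\mu\,v\cdot\nabla\beta}{\beta}\Big),\qquad\zeta=v\cdot(v\cdot\nabla)b .
$$
Now $\langle v\rangle=ub$ and $\langle v\otimes v\rangle=u^2b\otimes b+\mu\beta(I-b\otimes b)$. From $|b|=1$ and $\operatorname{div}B=0$ we get $\langle\zeta\rangle=\mu\beta\operatorname{div}b=-\mu\,b\cdot\nabla\beta$. Therefore
$$\langle p_H\rangle=A_H\circ\Pi. \tag{5}$$
The function $Sp_H$ is a polynomial of degree at most three in $v$. Its coefficients and their first derivatives in $(t,x)$ are bounded by $C\Lambda$ on $\Sigma_0$. Integrating (4) with $p=p_H$ proves the first claim.

If $\beta$ is constant, the terms of order $1/\varepsilon$ cancel in the derivative of $\tilde\Pi^\varepsilon_t(X_t,V_t)$, leaving $\dot Y=q_F(t,\beta t/\varepsilon,Y)$. We have $|q_F-q_H|=|F-H|$ and $|q_F|\le CR^2+|F|$. The function $\Theta=\int_0^\tau(q_H-\tilde A_H)\,d\tau'$ is periodic in $\tau$. It and its first derivatives in $(t,y)$ are bounded by $C\Lambda R^2$. It remains to integrate
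$$q_H-\tilde A_H=\frac\varepsilon\beta\Big[\frac d{dt}\Theta(t,\beta t/\varepsilon,Y)-\partial_t\Theta-q_F\cdot\nabla_y\Theta\Big].\qquad\square$$

## 3. Tightness and stability

**Lemma 2.** Assume (B) and (F). Consider families of curves with $\Phi_0=\mathrm{id}$ that satisfy condition 1 and the characteristic equations, for some $\varepsilon>0$ and some field $E$, with
$$\int|V_t|^2d\nu+\|E(t)\|_2^2\le\mathcal E\qquad(t\le T).$$
For each $\eta>0$ there are $R$ and a compact $\Sigma_0\subset\Omega$, independent of the family and of $\varepsilon$, with the following property. Outside a set of labels of $\nu$-measure at most $\eta$,
$$
f_0\le R,\qquad \sup_t|V_t|\le R,\qquad X_t\in\Sigma_0\ \text{for all }t,\qquad\int_0^T|E(t,X_t)|\,dt\le R. \tag{6}
$$
Any sequence of such families has a subsequence along which $\rho^n(t)\rightharpoonup\rho(t)$ in $L^1$ for every $t$, and $K*\rho^n\to K*\rho$ in $C([0,T];L^1_{\rm loc})$.

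*Proof.* Discard the labels with $f_0>M$ or $|z|>M$, for $M$ large. The remaining part of $\nu$ is transported to a density $h(t)\le M$. For all $r>0$,
$$\sigma(t,x):=\int\frac{h}{1+|v|}\,dv\le2\pi Mr^2+r^{-2}\int|v|^2h\,dv .$$
Optimizing in $r$ gives $\|\sigma(t)\|_2^2\le CM\mathcal E$. So the integral of
$$\int_0^T\frac{|E(t,X_t)|}{1+|V_t|}\,dt$$
over the remaining labels is at most $CT\mathcal E\sqrt M$. The magnetic force does no work, so this quantity bounds the variation of $\log(1+|V_t|)$. By Chebyshev's inequality, outside a set of measure $\eta/2$ the quantities $f_0$, $\sup|V_t|$, $\sup|X_t|$ and $\int|E(t,X_t)|dt$ are all at most some $R$. The positions of these good curves have density at most $CR^4$ at each time.

Cover $\mathcal N\cap\{|x|\le R\}$ by finitely many open balls of radii $r_i\le RT$, with $\sum r_i^2$ as small as we wish. A good curve meeting the $i$-th ball spends time at least $r_i/R$ in the doubled ball. Such curves therefore have measure at most $CTR^5r_i^2$. Choose the cover so that the sum of these bounds is at most $\eta/2$, and let $\Sigma_0$ be $\{|x|\le R\}$ minus the balls. This proves (6).

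By (6), the densities $f^n(t)$ and $\rho^n(t)$ are uniformly integrable and tight. Also
$$\Big|\int\varphi\,(\rho^n(t)-\rho^n(s))\Big|\le C\|\nabla\varphi\|_\infty|t-s|.$$
The Dunford–Pettis and Arzelà–Ascoli theorems give a subsequence converging weakly for every $t$. Along it, $\varphi*\rho^n\to\varphi*\rho$ locally uniformly in $(t,x)$ for every $\varphi\in C_c^\infty$. Finally, $K$ is the sum of such a $\varphi$, a function small in $L^1$, and a function small in $L^\infty$. $\square$

The next lemma is used in three settings:

| Setting | Phase space $\Gamma$ | Measure | Vector field |
|---|---|---|---|
| I | $\Omega\times\mathbb R^2$ | $m$ | $A_H$ |
| II ($\beta$ constant) | $\mathbb R^6$ | Lebesgue | $\tilde A_H$ |
| III ($\varepsilon$ fixed) | $\mathbb R^6$ | Lebesgue | $(v,\,H+v\times B/\varepsilon)$ |

In the lemma we write $m$ and $A_H$ in all three cases. Each field has the form $a(y)+c(y)H(t,x)$, where $a,c\in C^1(\Gamma)$ and $x$ is the position component of $y$.

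For smooth $H$, the local flow is injective and preserves $m$. In setting I this holds because $\operatorname{div}(\beta A_H)=u\operatorname{div}B=0$. In setting II, for each $\tau$, the field $q_H$ is the image of the divergence-free field $(v,H)$ under a volume-preserving diffeomorphism. Setting III is clear.

**Lemma 3.** Let $\rho\in L^1((0,T)\times\mathbb R^3)$ and $E=K*\rho$. Choose $\rho_k\in C_c^\infty$ converging to $\rho$ in $L^1$. Put $E_k=K*\rho_k$, and let $\Psi^k_{s,t}$ be the local flow of $A_{E_k}$ from time $t$ to time $s$.

Let $Y^n_t(z)$ be measurable families of continuous curves in $\Gamma$, with a common initial value $Y_0$ such that $(Y_0)_\#\nu=g_0m$. Assume:

- **(H1)** For each $\eta>0$ there are a compact $\Sigma\subset\Gamma$, a constant $M$, and, for large $n$, sets $\mathcal G_n$ with $\nu(\mathcal G_n^c)\le\eta$, such that curves with labels in $\mathcal G_n$ stay in $\Sigma$ and $(Y^n_t)_\#(1_{\mathcal G_n}\nu)\le Mm$ for all $t$.
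- **(H2)** The remainders $r^n_t=Y^n_t-Y_0-\int_0^tA_E(s,Y^n_s)\,ds$ satisfy $\sup_t|r^n_t|\to0$ in $\nu$-measure.

Then, for every $\gamma>0$,
$$
\lim_{k\to\infty}\limsup_{n\to\infty}\ \sup_{t\le T}\ \nu\Big\{\sup_{s\le T}|Y^n_s-\Psi^k_{s,t}(Y^n_t)|>\gamma\Big\}=0, \tag{7}
$$
where the distance is taken to be infinite if the flow is undefined. Moreover $Y^n\to Z\circ Y_0$ in $\nu$-measure, uniformly in time, where $Z$ is a family of integral curves of $A_E$ in $\Gamma$ with $(Z_t)_\#(1_{g_0>0}\,m)\le m$.

*Proof.* **A kernel estimate.** Put $J_\delta(x)=|x|^{-2}(\delta+|x|)^{-1}$. If $|x|\le|x'|$, then
$$|K(x)-K(x')|\le\frac C{|x|^2}\min\Big(1,\frac{|x-x'|}{|x|}\Big)\le C(\delta+|x-x'|)J_\delta(x).$$
Hence, for $\sigma\in L^1(\mathbb R^3)$ and $x,x'$ outside a null set,
$$
|K*\sigma(x)-K*\sigma(x')|\le C(\delta+|x-x'|)\big(J_\delta*|\sigma|(x)+J_\delta*|\sigma|(x')\big). \tag{8}
$$
Since $|K|$ and $J_\delta$ are radially decreasing,
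$$
\int_{|x|\le r}|K*\sigma|\le r\|\sigma\|_1,\qquad\int_{|x|\le r}J_\delta*|\sigma|\le4\pi\log(1+r/\delta)\,\|\sigma\|_1. \tag{9}
$$

**The logarithmic functional.** Fix $\eta$. We may assume that $\gamma<1$ and that the closed $\gamma$-neighbourhood $\Sigma'$ of $\Sigma$ lies in $\Gamma$. Let $0<\delta<\gamma/2$. Remove from $\mathcal G_n$ the labels with $\sup|r^n|>\delta/2$. Their measure tends to zero by (H2).

Fix $t$, and write $Y_s=Y^n_s$ and $Y'_s=\Psi^k_{s,t}(Y_t)$, with positions $X_s$ and $X'_s$. Let $I(z)$ be the largest interval containing $t$ on which $Y'$ exists and $|Y-Y'|\le\gamma$. On $I(z)$ define
$$w_s=Y_s-Y'_s-(r^n_s-r^n_t).$$
Then
$$w_t=0,\qquad|Y-Y'|\le\delta+|w|,\qquad\dot w=A_E(Y)-A_{E_k}(Y').$$
For another index $j$, put $e=E-E_j$ and split
$$
\dot w=\big[A_{E_j}(Y)-A_{E_j}(Y')\big]+\big[c(Y)e(X)-c(Y')e(X')\big]+c(Y')(E-E_k)(X').
$$
By (8),
$$
\frac{|\dot w|}{\delta+|w|}\le C_j+C|e(X)|+C\big(J_\delta*|\rho-\rho_j|\big)(X)+C\big(J_\delta*|\rho-\rho_j|\big)(X')+\frac C\delta|E-E_k|(X').
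$$
The constants do not depend on $n,k,t,\delta$, and $C$ does not depend on $j$.

For each $s$, restrict $\nu$ to $\{z\in\mathcal G_n:s\in I(z)\}$. The laws of $Y_s$ and $Y'_s$ are then at most $M1_{\Sigma'}m$, because $\Psi^k$ preserves $m$. So the laws of $X_s$ and $X'_s$ have bounded densities supported in a fixed ball. Integrating and using (9), we get
$$
\int_{\mathcal G_n}\sup_{I(z)}\log\Big(1+\frac{|w|}\delta\Big)d\nu\le C_j+C\|\rho-\rho_j\|_1\log\frac1\delta+\frac C\delta\|\rho-\rho_k\|_1 .
$$
If $I(z)\ne[0,T]$, then $|Y-Y'|=\gamma$ at an endpoint of $I(z)$, and the integrand is at least $\log(\gamma/\delta)$. Thus the $\limsup_n\sup_t$ in (7) is at most
$$
\eta+\frac{C_j+C\|\rho-\rho_j\|_1\log(1/\delta)+C\delta^{-1}\|\rho-\rho_k\|_1}{\log(\gamma/\delta)} .
$$
Let $k\to\infty$, then $\delta\to0$, then $j\to\infty$, then $\eta\to0$. This proves (7).

**The limit.** Taking $t=0$ in (7) shows that $Y^n$ is Cauchy in measure for the uniform norm. Its limit is also the limit of $\Psi^k_{\cdot,0}\circ Y_0$, so it has the form $Z\circ Y_0$. By (H1), almost every limit curve stays in a compact subset of $\Gamma$. Fatou's lemma along a subsequence gives
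$$\int_{g_0>0}\varphi(Z_t)\,dm\le\int\varphi\,dm\qquad(0\le\varphi\in C_c(\Gamma)).$$

Finally, we pass to the limit in the identity defining $r^n$. Outside a set of labels of small measure, both $Y^n$ and $Z\circ Y_0$ stay in a fixed compact set and have position laws of bounded density. There, by (9), replacing $E$ by the smooth field $E_j$ changes the integrals by at most $C\|\rho-\rho_j\|_1$ in $L^1(\nu)$. Letting $n\to\infty$ and then $j\to\infty$ shows that $Z$ consists of integral curves of $A_E$. $\square$

## 4. Proof of Theorem A

Let $\chi\ge0$ be a smooth radial mollifier supported in $|x|\le1/2$, and put $K^\delta=\chi_\delta*\chi_\delta*K$. By Newton's theorem, $K^\delta=K$ for $|x|\ge\delta$, and
$$
\|K-K^\delta\|_1\le\delta,\qquad|K^\delta|\le C(\delta+|x|)^{-2},\qquad|\nabla K^\delta|\le C(\delta+|x|)^{-3}. \tag{10}
$$

**Existence.** Fix $\varepsilon$. Replace $K$ by $K^{1/n}$ and $f_0$ by $f_01_{|z|\le n}$. The kernel is now bounded and Lipschitz, and speeds grow at most linearly in time. The usual contraction argument therefore gives a global measure-preserving flow $\Phi^n$. It conserves
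$$\int|v|^2f^n+\|\chi_{1/n}*K*\rho^n\|_2^2 .$$
This quantity is at most the energy of $f_0$, because the Coulomb energy is monotone in $\rho\ge0$. It also controls the $L^2$ norm of the force.

Lemma 2 applies after discarding the labels $|z|>n$. By (10), along a subsequence the forces converge in $L^1_{\rm loc}$ to $E=K*\rho$. Together with (6), this gives (H1) and (H2) in setting III. Lemma 3 yields limit curves, whose position law is $\rho(t)$. They satisfy conditions 1 and 2. Condition 3 follows by lower semicontinuity.

**Part (a).** Extract a subsequence by Lemma 2 and put $E=K*\rho$. The bound on $\|E^n\|_2$ upgrades the convergence of $E^n$ to $L^q_{\rm loc}$ for $q<2$. If $f_0\in L^2$, then $\rho^n$ is bounded in $L^{7/5}$ by the usual interpolation with the kinetic energy. So $E^n$ is bounded in $L^{21/8}$, and $q=2$ is allowed.

Let $Y^n=\Pi\circ\Phi^n$, and let $\mathcal G_n$ be the set where (6) holds. Then (H1) holds in setting I. Lemma 1 with $H=E_k$ gives, on $\mathcal G_n$,
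$$\sup_t|r^n_t|\le C_{\eta,k}\,\varepsilon_n+C_\eta\int_0^T\big(|E^n-E|+|E-E_k|\big)(s,X^n_s)\,ds .$$
Hence
$$\limsup_n\int_{\mathcal G_n}\sup_t|r^n_t|\,d\nu\le C_\eta\|\rho-\rho_k\|_1$$
for every $k$, which proves (H2). Lemma 3 gives $Z$ and the convergence of trajectories. The position law of $Z_t\circ\Pi$ is $\rho(t)$, so $Z$ solves (GC). If $\beta$ is constant, the same argument applies in setting II to $\tilde\Pi^{\varepsilon_n}_t\circ\Phi^n_t$, and defines $\tilde g$.

Let $\varphi\in C_c^\infty((0,T)\times\Omega\times\mathbb R^3)$. By (4), the integral $\int_0^T(\varphi-\langle\varphi\rangle)(t,\Phi^n_t)\,dt$ is $O(\varepsilon_n)$ on $\mathcal G_n$. It is bounded on the complement. Also, $\langle\varphi\rangle$ is a bounded continuous function of $(t,\Pi)$. Therefore $\int f^n\varphi\to\int(g\circ\Pi)\varphi$. Uniform integrability and tightness give weak convergence in $L^1$.

**Parts (b) and (c).** In case (b) put $\Pi^n_t=\Pi$. In case (c) put $\Pi^n_t=\tilde\Pi^{\varepsilon_n}_t$, work in setting II, and write $g$ for $\tilde g$. In both cases $Y^n_t=\Pi^n_t\circ\Phi^n_t$ and $f_0=g_0\circ Y_0$. The measure $m_+=(\Pi^n_t)_\#dz\le m$ does not depend on $n$ or $t$.

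For integrable $\varphi\ge0$ and any Borel set $U$, condition 1 gives
$$\int_U(f^n(t)-\varphi)\le\int_{D\cap(\Phi^n_t)^{-1}U}(f_0-\varphi\circ\Phi^n_t).$$
Taking $U=\{f^n(t)>\varphi\}$, we obtain
$$
\|f^n(t)-\varphi\|_1\le2\int_D(f_0-\varphi\circ\Phi^n_t)_+\,dz+\|\varphi\|_1-\|f_0\|_1. \tag{11}
$$

Choose $0\le h\in C_c(\Gamma)$ with $\|h-g_0\|_{L^1(m)}\le\eta$, and let $\omega_h$ be its modulus of continuity. Put $h_k(t)=h\circ\Psi^k_{0,t}$, with value zero where the flow is undefined. Apply (11) to $\varphi=h_k(t)\circ\Pi^n_t$. Since $\Psi^k$ preserves $m$, we have $\|\varphi\|_1\le\|f_0\|_1+\eta$. The integral in (11) is at most
$$
\eta+\nu\big\{|\Psi^k_{0,t}(Y^n_t)-Y_0|>\gamma\big\}+\int\min(f_0,\omega_h(\gamma))\,dz .
$$
Using (7) and then letting $\gamma\to0$, we find
$$\limsup_kd_k\le3\eta,\qquad d_k:=\limsup_n\sup_t\|f^n(t)-h_k(t)\circ\Pi^n_t\|_1 .$$
Push forward by $\Pi^n_t$. Lower semicontinuity of total variation gives $\|g(t)-h_k(t)\|_{L^1(m_+)}\le d_k$ for every $t$. Hence
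$$\limsup_n\sup_t\|f^n(t)-g(t)\circ\Pi^n_t\|_1\le6\eta .$$
This proves the case $p=1$. The general case follows by truncation, since $\|(f^n(t)-M)_+\|_p\le\|(f_0-M)_+\|_p$ and the same bound holds for the limit. $\square$

## 5. A density bound uniform in $\varepsilon$

**Proposition 4.** Assume (B+), $f_0\le M(1+|v|)^{-4}$ and $\int(1+|v|)f_0\le M$. There are $C_*=C_*(M,B)$ and $\varepsilon_0=\varepsilon_0(M,B,T)>0$ such that every bounded solution on a subinterval $[0,T']\subset[0,T]$, with $\varepsilon\le\varepsilon_0$, satisfies
$$\|\rho(t)\|_\infty\le C_*(1+t)^3,\qquad\|E(t)\|_\infty\le C_*(1+t)^2 .$$
The same holds for the regularized systems of Section 4, uniformly in $n$. It also holds for signed classical solutions whose datum satisfies the hypotheses in absolute value.

*Proof.* Put $Q(t)=1+\int_0^t\|E\|_\infty$. A curve with initial velocity $v_0$ satisfies $\big||V_t|-|v_0|\big|\le Q(t)$. By (1),
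$$f(t,x,v)\le M\big(1+(|v|-Q(t))_+\big)^{-4}. \tag{12}$$
Let $Q_*>1$ be a constant to be chosen, and consider an interval $[0,t_*]$ on which $Q\le Q_*$. There $\|\rho\|_\infty\le CMQ_*^3$. Choose $R=R(M,Q_*)$ so large that (12) gives
$$\int_{|v|>R}f\,dv\le1 .$$

Let $\delta=\varepsilon^{1/4}$ and
$$H(t,x)=K^\delta*\rho=\int K^\delta(x-X_t)\,d\nu .$$
By (10), $\|H\|_{C^1_{t,x}}\le CMQ_*\delta^{-3}$ and $\|E-H\|_\infty\le CMQ_*^3\delta$. A curve with $|V_t|\le R$ has speed at most $R+Q_*$ on $[0,t]$. The last component of $A_H$ vanishes, so for such a curve Lemma 1 gives
$$|\mu_t-\mu_0|\le C(M,B,T,Q_*)\,\varepsilon^{1/4}\le1,$$
provided $\varepsilon\le\varepsilon_0(M,B,T,Q_*)$.

By (B+), it follows that $|(V_t)_\perp|\le C(B)(1+|v_0|)$. We also have $|v_0|\ge(|V_t\cdot b(X_t)|-Q(t))_+$. Hence, by (1),
$$f(t,x,v)\le C(B)M\big(1+|v_\perp|+(|u|-Q(t))_+\big)^{-4}\qquad\text{for }|v|\le R .$$
Integrating in $v$ gives
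$$\|\rho(t)\|_\infty\le C_1Q(t),$$
where $C_1$ depends only on $M$ and $B$. In particular it does not depend on $Q_*$, $R$ or $T$.

The standard bound $\|E\|_\infty\le C\|\rho\|_1^{1/3}\|\rho\|_\infty^{2/3}$ now gives $Q'\le3C_2Q^{2/3}$ with $C_2=C_2(M,B)$. Thus $Q(t)\le(1+C_2t)^3$ on $[0,t_*]$. Choose $Q_*=1+(1+C_2T)^3$. By continuity $Q$ never reaches $Q_*$, and the estimates follow.

For the regularized systems, apply the additional mollifier to both $E$ and $H$. This does not increase any of the norms used. For signed classical solutions, apply the density estimates to $|f|$. $\square$

## 6. Proof of Theorem B

Proposition 4 and the construction in Section 4 give bounded solutions of (VP) for $\varepsilon\le\varepsilon_0$, with the stated density bound. Theorem A then gives a bounded solution of (GC). We prove (2) for an arbitrary bounded solution $(Z,g,E)$ of (GC). Uniqueness follows, because any two such solutions are then limits of the same family.

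**Bounds on the limit.** Put $W=(u^2+2\beta\mu)^{1/2}$, so that $W\circ\Pi=|v|$. Along $Z$ we have $\frac d{dt}W^2=2u\,b\cdot E$. So $W$ changes by at most a constant on $[0,T]$, and
$$g(t)\le C_\lambda e^{-\lambda W}\qquad\text{for every }\lambda>0. \tag{13}$$
It follows that $\rho$ and the current $j=2\pi B\int ug\,du\,d\mu$ are bounded in $L^1\cap L^\infty$.

For $\delta\le1/2$ put $H_\delta=K^\delta*\rho$. Differentiating along the curves gives $\partial_tH_\delta=-\sum_i\partial_iK^\delta*j_i$. By (10),
$$
\|E-H_\delta\|_\infty\le C\delta,\qquad\Lambda_\delta:=1+\|H_\delta\|_{C^1_{t,x}}\le C\log(1/\delta). \tag{14}
$$

**Comparison of trajectories.** Take $H=H_\varepsilon$ and $\Lambda=\Lambda_\varepsilon$. Fix a label $z=(x,v)$, and write
$$Y^\varepsilon=\Pi\circ\Phi^\varepsilon=(X^\varepsilon,U^\varepsilon,\mu^\varepsilon),\qquad Y=Z\circ\Pi=(X,U,\mu).$$
On both curves $W\le R:=|v|+C$, with $C\ge1$. Put $e(s)=|E^\varepsilon-E|(s,X^\varepsilon_s)$. Lemma 1 and (14) give
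$$
\Big|Y^\varepsilon_t-Y_t-\int_0^t\big(A_H(Y^\varepsilon)-A_H(Y)\big)ds\Big|\le CR^4\Big(\varepsilon\Lambda+\int_0^te\,ds\Big).
$$

Set $\ell=R+\sqrt\Lambda$ and
$$d=|X^\varepsilon-X|+\ell^{-1}\big(|U^\varepsilon-U|+|\mu^\varepsilon-\mu|\big).$$
The first two components of $A_H(Y^\varepsilon)-A_H(Y)$ are bounded by
$$|U^\varepsilon-U|+CR|X^\varepsilon-X|\qquad\text{and}\qquad C(\Lambda+R^2)|X^\varepsilon-X|+C|\mu^\varepsilon-\mu|,$$
and the third is zero. In the weighted norm defining $d$, this difference is at most $C\ell d$. Gronwall's lemma yields
$$
d(t)\le CR^4\Big(\varepsilon\Lambda e^{C\ell t}+\int_0^te^{C\ell(t-s)}e(s)\,ds\Big). \tag{15}
$$

**Closing the estimate.** Let $\omega=R^5e^{CRT}$. By (F+), $\omega\in L^2(\nu)$ and $\omega^2f_0\le Ce^{-|v|}\le C'e^{-|V^\varepsilon_s|}$. Then (1) gives
$$\|\omega e(s)\|_{L^2(\nu)}\le C\|E^\varepsilon(s)-E(s)\|_2 .$$

Loeper's inequality [12] states that bounded nonnegative densities of equal finite mass satisfy
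$$\|K*(\rho_1-\rho_2)\|_2\le\max_i\|\rho_i\|_\infty^{1/2}\,W_2(\rho_1,\rho_2).$$
Apply it to the position laws of the labels $|z|\le n$ and let $n\to\infty$. This gives
$$\|E^\varepsilon(s)-E(s)\|_2\le C\Delta(s),\qquad\Delta(s):=\|X^\varepsilon_s-X_s\|_{L^2(\nu)} .$$
The function $\Delta$ is bounded, because $|X^\varepsilon-X|\le2RT$.

Put $\kappa=C\sqrt\Lambda$ and take the $L^2(\nu)$ norm in (15):
$$\Delta(t)\le C\varepsilon\Lambda e^{\kappa t}+C\int_0^te^{\kappa(t-s)}\Delta(s)\,ds .$$
Gronwall's lemma for $e^{-\kappa t}\Delta(t)$ gives $\Delta\le C\varepsilon\Lambda e^{\kappa T}$. Insert this in (15) and use $|Y^\varepsilon-Y|\le\ell d\le2R\sqrt\Lambda\,d$. The left side of (2) is then at most
$$C\varepsilon\,e^{C\sqrt{\Lambda_\varepsilon}}. \tag{16}$$
With (14), this proves (2).

**Hölder data.** Let $f_0$ be $\alpha$-Hölder. By (16), it suffices to bound $\Lambda_\varepsilon$ independently of $\varepsilon$.

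By (14), $E$ is bounded and log-Lipschitz in $x$. So $A_E$ has a unique flow on $\{\mu\ge0\}$. This flow preserves $m$, and $g(t)=g_0\circ Z_t^{-1}$.

Take $y=(x,u,\mu)$ and $y'=(x',u,\mu)$ with $\delta=|x-x'|\le1/2$. By (B+), $W(y')$ is comparable to $W=W(y)$. The backward trajectories from $y$ and $y'$ solve the equation of $A_{H_\delta}$ up to an error $C\delta$. The weighted Gronwall argument above, now with $\ell=C(1+W)+\sqrt{\Lambda_\delta}$, gives
$$|Z_t^{-1}y-Z_t^{-1}y'|\le C\ell e^{C\ell}\delta\le Ce^{CW}\delta^{1/2}.$$

The value $g_0(x,u,\mu)$ is the mean of $f_0(x,\cdot)$ over a circle orthogonal to $b(x)$, with centre $ub(x)$ and radius $\sqrt{2\beta(x)\mu}$. Hence, at fixed $\mu$, the function $g_0$ is $\alpha$-Hölder in $(x,u)$ on $\{W\le R\}$, with constant $C(1+R)^\alpha$. Therefore
$$|g(t,y)-g(t,y')|\le Ce^{CW}\delta^{\alpha/2}.$$
Taking the geometric mean with the bound from (13), for $\lambda$ large, we get
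$$|g(t,y)-g(t,y')|\le Ce^{-W}\delta^{\alpha/4}.$$
Thus $\rho(t)$ and $j(t)$ are bounded in $C^{\alpha/4}\cap L^1$. For $\sigma$ in this space,
$$
\nabla K^\varepsilon*\sigma(x)=\int_{|y|<1}\nabla K^\varepsilon(y)\big(\sigma(x-y)-\sigma(x)\big)dy+\sigma(x)\int_{|y|=1}K\otimes n\,dS+\int_{|y|>1}\nabla K(y)\,\sigma(x-y)\,dy .
$$
By (10), each term is bounded uniformly in $\varepsilon$. Hence $\Lambda_\varepsilon\le C$, and the rate is $C\varepsilon$.

**Optimality.** Let $B=b$ be a constant unit vector. Take $0\le f_0\in C_c^\infty$ whose momentum $P_0=\int vf_0$ is nonzero and orthogonal to $b$. Since $\int\rho^\varepsilon E^\varepsilon=0$, the momentum satisfies $\dot P=P\times b/\varepsilon$. So $\int(X^\varepsilon_t-x)\,d\nu$ is orthogonal to $b$ and has length $2\varepsilon|P_0|\,|\sin(t/2\varepsilon)|$. Guiding-centre trajectories move parallel to $b$. Therefore, when $\pi\varepsilon\le T$,
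$$\sup_{t\le T}W_1(\rho^\varepsilon(t),\rho(t))\ge2|P_0|\,\varepsilon .\qquad\square$$

## 7. Proof of Theorem C

By Whitney's theorem [15], a smooth even function of $s$ is a smooth function of $s^2$, also in the presence of parameters. Hence every smooth gyrotropic function has the form $h\circ\Pi$, with $h$ smooth on $\{\mu\ge0\}$.

**The limit is smooth.** The function $g$ has compact support on bounded time intervals. Section 6 gives $\rho\in L^\infty_tC^{0,\gamma}$ for some $\gamma\in(0,1)$. If $\rho\in L^\infty_tC^{r,\gamma}$, Schauder estimates give $E\in L^\infty_tC^{r+1,\gamma}$. Then the flow is locally $C^{r+1,\gamma}$, and so are $g$ and $\rho$. By induction $g$ is smooth in $(x,u,\mu)$. The equation gives smoothness in $t$.

**The expansion.** Write $E[F]=K*\int F\,dv$ and
$$\mathcal T_k=(\partial_t+v\cdot\nabla_x)F_k+\sum_{i+j=k}E[F_i]\cdot\nabla_vF_j .$$
We construct $F_k$ so that $\mathcal LF_0=0$ and $\mathcal LF_k=-\mathcal T_{k-1}$ for $k\ge1$. By (5),
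$$\big\langle(\partial_t+v\cdot\nabla_x+H\cdot\nabla_v)(h\circ\Pi)\big\rangle=(\partial_th+A_H\cdot\nabla h)\circ\Pi .$$
So $F_0=g\circ\Pi$ gives $\langle\mathcal T_0\rangle=0$.

Suppose $F_0,\dots,F_{k-1}$ are constructed and $\langle\mathcal T_{k-1}\rangle=0$. Put
$$F_k=-S\mathcal T_{k-1}+g_k\circ\Pi .$$
Then $\mathcal LF_k=-\mathcal T_{k-1}$ for any choice of $g_k$. The condition $\langle\mathcal T_k\rangle=0$ reads
$$\partial_tg_k+A_E\cdot\nabla g_k+\big(b\cdot E[g_k\circ\Pi]\big)\,\partial_ug=\sigma_k ,$$
where $\sigma_k$ is smooth and determined by $F_0,\dots,F_{k-1}$. Inductively, $\sigma_k(t)$ is supported in $\operatorname{supp}g(t)$.

The nonlocal term is a bounded linear operator on $C^r$ functions with that support, for every $r$. Picard iteration along the flow of $A_E$ therefore gives a smooth solution with $g_k(0)=0$, supported in the same set. This completes the induction.

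**The error.** The sum $F=\sum_{k\le N}\varepsilon^kF_k$ solves (VP) up to a residual $\mathcal R$ with $\sup_{t\le T}\|\mathcal R\|_2\le C\varepsilon^N$.

A datum in $C^1_c$ generates a local classical solution, which continues as long as its velocity support stays bounded. This standard fact does not use the sign of the datum; see [16], and [6, §4] for the magnetic term. By Proposition 4, for $\varepsilon\le\varepsilon_0$ the solution $f^\varepsilon$ exists on $[0,T]$ and is supported in a ball independent of $\varepsilon$.

The difference $h=f^\varepsilon-F$ satisfies
$$\Big(\partial_t+v\cdot\nabla_x+\big(E^\varepsilon+\varepsilon^{-1}v\times B\big)\cdot\nabla_v\Big)h=-E[h]\cdot\nabla_vF-\mathcal R .$$
The transport field is divergence-free. Since $K\in L^1_{\rm loc}$ and the supports are uniformly bounded, Young's inequality gives $\|E[h]\cdot\nabla_vF\|_2\le C\|h\|_2$. Hence
$$\frac d{dt}\|h\|_2\le C\|h\|_2+C\varepsilon^N .$$
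Gronwall's lemma and the bound $\|\varepsilon^NF_N\|_2\le C\varepsilon^N$ finish the proof. $\square$
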